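# The Forward-Backward algorithm does not oscillate: finite identification without qualification conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the forward-backward algorithm for a sum $g+h$ of subanalytic functions, convex or not, where $\nabla h$ is $L$-Lipschitz continuous. For stepsizes below $1/L$, we prove that a bounded sequence of iterates eventually stays inside, or eventually stays outside, every subanalytic set. Supports, ranks and active strata therefore become constant after finitely many iterations, with no qualification condition. The threshold $1/L$ is sharp already for the Lasso. The theorem is the counterpart, for the algorithm itself, of the strong form of Thom's gradient conjecture. It also shows that each run converges finitely, Q-superlinearly, Q-linearly, or exactly at one of the sublinear rates given by a Łojasiewicz exponent.

## 1 Introduction

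The forward-backward (FB) algorithm minimizes $f=g+h$ by alternating a gradient step on $h$ and a proximal step on $g$. In inverse problems, $g$ is designed to produce a structure, such as a small support or a low rank, and the iterates are usually seen to settle on one structure.

This matters for convergence rates. Garrigos, Rosasco and Villa [14] showed that a Łojasiewicz inequality on an arbitrary set $\Omega$ gives rates, provided that the iterates stay in $\Omega$. Smaller sets have better geometry, so one wants to know which sets capture the iterates. We prove that, for subanalytic problems and stepsizes below $1/L$, *every subanalytic set either captures the iterates or is eventually avoided by them*.

**Previous work on identification.** Partly smooth manifolds are identified in finite time under the qualification condition $0\in\operatorname{ri}\partial f(x_\infty)$ [16, 19]. Without that condition, Fadili, Malick and Peyré [12] showed, for mirror-stratifiable $g$, that the stratum of $x_n$ eventually lies between two given strata. This is the localization used in [14, Section 4.2]. It allows the iterates to switch forever between intermediate strata. The finite length theorem of [2] does not exclude such switching either.

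**Previous work on oscillation.** Kurdyka, Mostowski and Parusiński [18] proved Thom's conjecture that the secants of an analytic gradient trajectory converge; see [7] for related rates. The strong form of the conjecture, due to Moussu, asks that the trajectory not oscillate across any analytic set (see also [18, Conjecture F]). It was proved on surfaces [15] and in special three-dimensional cases [13, 23], and [9] lists it as open in most cases. Convexity and smoothness alone do not prevent spiralling [5].

Our subject is the discrete algorithm, for which we know of no earlier general non-oscillation theorem. A statement about flows would not imply one. The iterates can jump across scales, the proximal map can be set-valued, and the FB map is not a gradient. The conclusion is in fact false for stepsizes above $1/L$.

**A key observation.** An FB step composes the subdifferentials of two convex functions. This form survives if we subtract a moving center from the iterates and divide by a moving scale. We take centers and scales in a maximal field $\mathbb H$ of non-oscillating sequences, and show that every approximation of $(x_n)$ in $\mathbb H$ can be improved unless it is exact. If none were exact, a reduced recursion would have a non-oscillating solution outside $\mathbb H$, contradicting maximality.

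Several tools are borrowed. Fields of sequences go back to Boshernitzan [6], and our treatment of non-terminating approximations is inspired by asymptotic differential algebra [1]. We also use Kurdyka's desingularization [17], the bounded motion of tame sets [8], and the comparison of radial and spherical motion in [18].

**Paper contents.** Section 2 fixes the setting and Section 3 states the results. Section 4 introduces $\mathbb H$. Sections 5 and 6 contain the two halves of the proof. The technical lemmas are proved in the Appendix.

## 2 The forward-backward algorithm: notation and background

*Subanalytic* means globally subanalytic, that is, definable in the o-minimal structure $\mathbb R_{\rm an}$. We write $\partial$ for the Fréchet subdifferential, $\delta_B$ for an indicator function, and $D_\chi(y,b)=\chi(y)-\chi(b)-\langle\nabla\chi(b),y-b\rangle$. We often use the following chain rule: if $v\in\partial F(c(t))$, and both $c$ and $F\circ c$ are differentiable at $t$, then $(F\circ c)'(t)=\langle v,c'(t)\rangle$.

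**Assumption 2.1.** The function $g:\mathbb R^N\to\,]-\infty,+\infty]$ is proper and lower semicontinuous, and $h:\mathbb R^N\to\mathbb R$ has an $L$-Lipschitz gradient. Their restrictions to closed balls are subanalytic. The stepsize satisfies $\lambda\in\,]0,1/L[$, and $(x_n)$ is a bounded sequence with
$$x_{n+1}\in\operatorname{prox}_{\lambda g}\big(x_n-\lambda\nabla h(x_n)\big).$$

This covers analytic or semialgebraic losses with Lipschitz gradient, combined with the $\ell^1$, group and nuclear norms, total variation, $\ell^0$, rank, or semidefinite constraints. By [2], $(x_n)$ converges to a critical point $x_\infty$, and $f(x_n)\to f(x_\infty)$.

**Lemma 2.2 (Two convex functions).** There are subanalytic convex functions $\chi,\psi:\mathbb R^N\to\mathbb R$, with $\chi$ strongly convex and $\nabla\chi$ Lipschitz, and a sequence $(y_n)$, such that
$$x_n=\nabla\chi(y_n),\qquad x_{n+1}\in\partial\psi(y_n).\tag{2.1}$$

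*Proof.* The function $\vartheta=\frac12\|\cdot\|^2-\lambda h$ is strongly convex with Lipschitz gradient. Put $y_n=\nabla\vartheta(x_n)$ and $\psi=(\lambda g+\frac12\|\cdot\|^2+\delta_B)^*$, where the closed ball $B$ contains the iterates. Then $x_{n+1}$ attains the supremum defining $\psi(y_n)$.

Take $\varepsilon>0$ such that $\vartheta_0=\vartheta-\varepsilon\|\cdot\|^2$ is strongly convex. Its conjugate is subanalytic on balls. For a large ball $B'$, the function $(\vartheta_0^*+\delta_{B'})^*+\varepsilon\|\cdot\|^2$ is subanalytic, strongly convex, has Lipschitz gradient, and equals $\vartheta$ near $B$. Let $\chi$ be its conjugate. ∎

## 3 Finite identification and exact rates

**Theorem 3.1 (Non-oscillation).** Let Assumption 2.1 hold. For every $l\in\mathbb N$ and every subanalytic set $A\subset\mathbb R\times(\mathbb R^N)^{l+1}$, the set
$$\{n\in\mathbb N\mid (n,x_n,\dots,x_{n+l})\in A\}$$
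is finite or has a finite complement.

**Corollary 3.2 (Finite identification).** Under Assumption 2.1, for any finite partition of $\mathbb R^N$ into subanalytic sets, one of the sets contains $x_n$ for all large $n$. In particular the support, the sign pattern, the active groups and, for matrices, the rank of $x_n$ are eventually constant.

The next corollary is proved in Appendix A.5.

**Corollary 3.3 (Exact rates).** Let Assumption 2.1 hold, and suppose that $(x_n)$ is not eventually constant. Then the following limits exist:
$$\varrho=\lim\frac{\|x_{n+1}-x_\infty\|}{\|x_n-x_\infty\|}\in[0,1],\qquad \lim\frac{x_n-x_\infty}{\|x_n-x_\infty\|}=\lim\frac{x_n-x_{n+1}}{\|x_n-x_{n+1}\|}.$$
If $\varrho=1$, there are a rational $p>2$ and constants $A,B>0$ such that
$$\|x_n-x_\infty\|\sim A\,n^{-1/(p-2)},\qquad f(x_n)-f(x_\infty)\sim B\,n^{-p/(p-2)}.$$

Thus the sublinear orders of [14, Theorem 4.1] are attained by every sublinear run, with an exponent $p$ depending on the run.

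**Remark 3.4 (On the sharpness of the stepsize).** Let $\delta=\lambda L-1\in\,]0,1[$. On $\mathbb R^2$, put
$$\bar x=(1,0),\qquad M=-\frac\delta2\begin{pmatrix}1&1\\1&1\end{pmatrix},\qquad g=\|\cdot\|_1,\qquad h(x)=\frac1{2\lambda}\langle(I-M)(x-\bar x),x-\bar x\rangle-x_1-x_2 .$$
Up to a constant, this is a strongly convex Lasso problem with Lipschitz constant $L$. A small error $e=x-\bar x$ is mapped to $\big((Me)_1,\max\{(Me)_2,0\}\big)$. If $e_1+e_2\ne0$, this sum changes sign at every step, and the support alternates forever between $\{1\}$ and $\{1,2\}$.

Theorem 3.1 also fails at $\lambda=1/L$. For $g=\delta_{\{-1,1\}}$, $h(x)=x^2/2$ and $\lambda=1$, every sequence of signs is an FB sequence.

**Remark 3.5 (On the final stratum).** The final stratum need not contain $x_\infty$. For $f(x)=|x|+\frac12(x-1)^2$ and $x_0>0$, we get $x_n=(1-\lambda)^nx_0$.

## 4 Tame fields of sequences

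### 4.1 Models and orders of magnitude

A *model* is an elementary extension $K$ of $\mathbb R_{\rm an}$. We use cell decomposition, definable choice and the exchange property in models [10]. For a tuple $a$ in a larger model, $K\langle a\rangle$ is the model formed by the values at $a$ of all $K$-definable functions.

We write $a\lesssim b$ if $|a|\le C|b|$ for some real $C$, and $a\ll b$ if this holds for every real $C>0$. We write $a\asymp b$ if $a\lesssim b\lesssim a$, and $a\sim b$ if $a-b\ll b$. *Bounded* means $\lesssim1$, and *infinitesimal* means $\ll1$. For sequences, these relations refer to large $n$.

A nonnegative definable function with an upper bound in $K$ takes a value at least half its supremum. Hence, when $K\neq\mathbb R$, an estimate of the above kinds that holds at every $K$-point of a definable set holds uniformly. We call this the *supremum principle*.

The preparation theorem [20, 21] states that a subanalytic function $F(a,t)$, with $t\in\mathbb R$, has on each piece of a finite subanalytic partition the form
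$$A(a)\,|t-c(a)|^{\alpha}\,V\big(b_1(a)|t-c(a)|^{\alpha_1},\dots,b_l(a)|t-c(a)|^{\alpha_l}\big).\tag{4.1}$$
The exponents are rational and $A,c,b_j$ are subanalytic. The arguments of $V$ stay in a compact set near which $V$ is analytic and positive.

**Lemma 4.1.** Let $K$ be a model.

i) If $F$ is $K$-definable in one variable, then $F'(t)\lesssim F(t)/\operatorname{dist}(t,Z)$ outside a finite set $Z$. In a definable family, $Z$ is definable, and its size and the constant are uniform.

ii) Let $s>0$ satisfy $s\not\asymp k$ for all $k\in K$. Call $ks^\alpha$, with $k\in K$ and $\alpha\in\mathbb Q$, a *monomial*. Each nonzero $c\in K\langle s\rangle$ is equivalent to a monomial, and $s\partial_sc\lesssim c$. If $c$ is bounded, it is an analytic function of finitely many infinitesimal monomials, so $s\partial_sc\ll1$. If $c\notin K$, then $c-k\asymp k's^\alpha$ for some $k,k'\in K$ and $\alpha\ne0$.

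iii) A finitely generated model contains no infinite sequence $M_j\gg1$ such that $M_{j+1}^l\ll M_j$ for all $j,l$.

*Proof.* For i), differentiate (4.1). For ii), use (4.1) and write the distance from $s$ to the center $k$ as $s|1-k/s|$ or $|k||1-s/k|$. For the last assertion of ii), exchange gives $s\in K\langle c\rangle$, so $s\asymp A|c-k|^\alpha$ by (4.1). Item iii) follows from the valuation inequality [11]: a model with $m$ generators has at most $m$ elements that are multiplicatively independent modulo $\asymp$. ∎

The following form of Kurdyka's argument is proved in Appendix A.1.

**Lemma 4.2 (Critical values).** Let $E,z,\xi$ be $K$-definable maps on a set $\Sigma$, with $dE=\langle\xi,dz\rangle$ along definable curves.

i) There are finitely many $c_i\in K$ such that $\min_i|E-c_i|\lesssim\|z\|\|\xi\|$ on $\Sigma$.

ii) If $z$ is bounded, the $c_i$ can be chosen so that each complementary interval meeting $E(\Sigma)$ carries a bounded increasing definable function $\Theta$ with $\Theta'(E)\|\xi\|\ge1$. With $d(t)=\min_i|t-c_i|$, we have $\Theta'(t)\lesssim1/d(t)$, and $\Theta'(t')\asymp\Theta'(t)$ for $|t'-t|\le d(t)/2$.

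iii) Suppose that $\Sigma$ is the graph of $\partial F$, where $F$ is continuous on a closed bounded domain, and that $E=F(z)$. If $t\le F(z)$ lie in one such interval, then $\operatorname{dist}(z,[F\le t])\le\Theta(F(z))-\Theta(t)$.

### 4.2 A maximal field

We identify sequences that agree for large $n$. We write $a^+=(a_{n+1})$, $a^-=(a_{n-1})$ and $\hat a=a^+/a$.

**Definition 4.3.** A *tame field* is a set of real sequences that is closed under subanalytic functions and under $a\mapsto a^+$, and in which every tuple eventually stays inside or outside each subanalytic set.

A tame field is a model. A first-order statement holds in it exactly when it holds for all large $n$. By Zorn's lemma, we fix a field $\mathbb H$ that is **maximal among the tame fields which are unions of finitely generated tame subfields**. It has the following properties.

- **Extension.** Suppose that a vector sequence $q$ eventually stays inside or outside each $\mathbb H$-definable set, and that $q^+=Z(q)$ with $Z$ definable over $\mathbb H$. Then $\mathbb H\langle q\rangle$ belongs to the same class, so the coordinates of $q$ lie in $\mathbb H$.

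- **Monotone recursions.** The extension property applies when $q$ is scalar and $Z$ is strictly increasing on $\mathbb H$ or on $\mathbb H_{>0}$. Indeed, for $k\in\mathbb H$ the sign of $Z(k)-k^+$ is eventually constant, and then so is the sign of $q-k$. Thus $\mathbb H$ contains $n$, partial sums, and partial products of positive elements. It also contains $M^\alpha$ for real $\alpha$ when $M>0$ and $\hat M\asymp1$.

- **The shift is an automorphism.** It embeds each finitely generated tame subfield into itself, and is onto by exchange.

- **Bounded elements have finite length**, because they are eventually monotone.

The letter $\beta$ always denotes a positive summable element of $\mathbb H$, which may change from line to line. The supremum principle also applies to bounds by such elements. An element of a model containing $\mathbb H$ is *negligible* if it is $\lesssim\beta$ for some $\beta$. Otherwise it is $\gg\beta$ for every $\beta$.

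**Theorem 4.4.** Every bounded sequence $(x_n)$ satisfying (2.1), with $\chi,\psi$ as in Lemma 2.2, belongs to $\mathbb H^N$.

Theorem 3.1 follows at once from this statement, which we prove in the next two sections.

## 5 Every error has a leading term

A *system* consists of sequences $p,w$ and $\mathbb H$-definable families of finite convex functions $\chi_n,\Psi_n$ such that
$$p_n=\nabla\chi_n(w_n),\qquad p_{n+1}\in\partial\Psi_n(w_n).$$
We require $\chi_n(0)=0$ and $\nabla\chi_n(0)=0$, with $\chi_n$ strongly convex and $\nabla\chi_n$ Lipschitz, uniformly in $n$. For $k\in\mathbb H_{>0}$, the *rescaled* sequences $p/k,w/k$ form a system with the functions $\chi_n(k\,\cdot)/k^2$ and $\Psi_n(k\,\cdot)/(kk^+)$.

**Theorem 5.1.** In a system, suppose that $\|p\|$ is bounded by an element of $\mathbb H$ and is not eventually zero. Then, for some $k\in\mathbb H_{>0}$, the sequence $p/k$ has finite length and a nonzero limit.

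### 5.1 Ascent with moving parameters

A *gap* is a partition $\mathbb H_{>0}=\mathcal D\cup\mathcal U$, with $\mathcal U\ne\emptyset$, such that $k\ll k'$ for all $k\in\mathcal D$ and $k'\in\mathcal U$. It defines a model $\mathbb H\langle s\rangle$ with $s>0$ and $\mathcal D<s<\mathcal U$. A first-order statement true in this model holds for all large $n$ and all real $s$ in some *region* $\rho_{-,n}<s<\rho_{+,n}$. Here $\rho_+\in\mathcal U$ and $\rho_-\in\mathcal D$, with $\rho_-=0$ if $\mathcal D$ is empty.

Let $K$ be $\mathbb H$ or $\mathbb H\langle s\rangle$. In the second case we are given radii $r_n$. A subscript $n$ on a $K$-definable object means evaluation at $n$, or at $(n,r_n)$; we omit it on scalars. An interval $J$ of integers is *far enough* if it starts late enough and its radii lie in a small enough region.

Let $X\subset\mathbb R^N$ be a closed ball or the unit sphere. Let $\varphi:X\to K$ be continuous and definable. Let $v:X\to K^N$ be definable, bounded and bi-Lipschitz with real constants. Let $c_i$ be the critical values that Lemma 4.2 gives for $\varphi\circ v^{-1}$.

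For points $u_n\in X$, put $t_n=\varphi_n(u_n)$ and $\Delta_n=\|u_{n+1}-u_n\|$. We assume the following for $n,n+1\in J$, uniformly over the intervals considered.

**(H1)** $\varphi_n(u)\ge t_n+c\Delta_n^2-C\|u-u_{n+1}\|^2$ for all $u\in X$, with real $c,C>0$.

**(H2)** The function $\varphi_n\circ v_n^{-1}$ has a subgradient of norm $\lesssim\Delta_n$ at $v_n(u_n)$.

**(H3)** There are $\omega_i\in K_{\ge0}$ with $\omega_i-\omega_j\lesssim c_i-c_j$ and the following property. For every bounded definable set $S$ and every real $\varepsilon'>0$, there is $\beta$ such that, for $J$ far enough, each point of $S_{n+1}$ lies within distance
$$\sigma_n=\beta_n+\varepsilon'\min_i\big(\omega_i+|t_n-c_i|+\Delta_n\big)$$
of $S_n$.

A sum over an interval will run over the $n$ such that $n$ and $n+1$ both belong to it.

**Lemma 5.2.** Assume (H1)–(H3).

i) Let $\gamma\in K_{>0}$ be non-negligible, and let $\ell\in K$ satisfy $|\ell-c_i|\gtrsim\omega_i+\gamma$ for all $i$. For $J$ far enough, $t_n\ge\ell_n$ implies $t_{n+1}>\ell_{n+1}$.

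ii) For every real $\varepsilon>0$ there is a real $C_\varepsilon$ with the following property. Each far enough $J$ splits into consecutive, possibly empty, intervals $J_i$, in increasing order of $c_i$, such that for every interval $I\subset J_i$,
$$\sum_I\big(\Delta_n+|t_n-c_i|\big)\le C_\varepsilon+\varepsilon\sum_I\omega_i .\tag{5.1}$$

The proof is in Appendix A.2.

**Proposition 5.3 (Bounded systems).** If $p$ is bounded, it has finite length. Moreover, every interval of $\mathbb H$ of non-negligible length contains a level $\ell$ such that $\Psi_n(w_n)-\chi_n(w_n)-\ell_n$ has eventually constant sign.

*Proof.* Take $K=\mathbb H$, $u_n=p_n$, a ball $X$ containing them, $v=\nabla\chi_n^*$ and $\varphi=(\Psi_n-\chi_n)\circ v$. Convexity of $\Psi_n$ gives
$$\varphi_n(u)-t_n\ge D_{\chi_n}\big(w_n,v_n(p_{n+1})\big)-D_{\chi_n}\big(v_n(u),v_n(p_{n+1})\big),$$
which implies (H1). The subgradient $p_{n+1}-p_n$ gives (H2).

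Every $\mathbb H$-point of $S^+$ has the form $a^+$ with $a\in S$, and $a^+-a$ is summable. The supremum principle gives (H3) with $\omega_i=0$. Now apply Lemma 5.2, choosing $\ell$ at non-negligible distance from the $c_i$. ∎

### 5.2 Proof of Theorem 5.1

Put $R=\|p\|$, $\mathcal U=\{k\in\mathbb H_{>0}\mid R\lesssim k\}$ and $\mathcal D=\mathbb H_{>0}\setminus\mathcal U$. If $\limsup R/k>0$ for some $k\in\mathcal U$, Proposition 5.3 applied to $p/k$ concludes the proof. We therefore assume that
$$R\ll k\quad\text{for all }k\in\mathcal U,\tag{5.2}$$
and seek a contradiction. Let $K=\mathbb H\langle s\rangle$ be the model of this gap.

**Step 1: excluding jumps.** We claim that there are $k_-\in\mathcal D$ and $k_+\in\mathcal U$, with $\hat k_-\asymp\hat k_+$, for which one of the following holds.

- **(S)** $R_n$ eventually lies in every region, and $R^+/R\asymp\hat k_-$.
- **(E)** For $\rho$ in a cofinal subset of $\mathcal D$, the set $\{n\mid R_n>\rho_n\}$ consists of infinitely many finite intervals, called excursions. On late excursions, $R\asymp\rho$ at both ends and $R^+/R\asymp\hat k_-$, with constants independent of $\rho$.

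Cover the unit sphere by finitely many small caps $X_j$, and put
$$m_j(n,s)=\inf\{\|w\|\mid s\theta\in\partial\Psi_{n-1}(w)\text{ for some }\theta\in X_j\}.$$
If $p_n/R_n\in X_j$, then
$$m_j(n,R_n)\lesssim R_{n-1},\qquad R_n\lesssim m_j(n+1,s)\quad\text{for all }s>CR_{n+1}.\tag{5.3}$$
The first bound holds by definition. For the second, let $s\theta\in\partial\Psi_n(w)$ with $\theta\in X_j$ and $\|w\|/R_n$ small. Strong convexity of $\chi_n$ and the smallness of the cap give $\langle\theta,w_n-w\rangle\ge cR_n$. Monotonicity gives $\langle p_{n+1}-s\theta,w_n-w\rangle\ge0$. Hence $s\le CR_{n+1}$.

In $K$, each $m_j$ is $0$, $+\infty$, or comparable to a monomial. Group the $m_j$ into classes under $\asymp$. Shrink the region so that distinct classes differ by a factor larger than all the constants below.

By (5.2) and (5.3), when $R_n$ is in the region its class is neither $0$ nor $+\infty$. The class cannot increase while $R$ stays in the region. If the class $m=\kappa s^\alpha$ occurs at both $n$ and $n+1$, then
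$$R_n\asymp\kappa_{n+1}R_{n+1}^\alpha .\tag{5.4}$$

*Suppose that no $\rho\in\mathcal D$ satisfies $R_n\le\rho_n$ infinitely often.* Then $R_n$ eventually lies in every region. This includes the case $\mathcal D=\emptyset$, where (5.3) forbids $R_{n-1}=0<R_n$ for large $n$. The class is eventually constant.

If $\alpha\le0$, then (5.3) and (5.4) give $R_n\asymp m(n+1,\rho_+)$. If $\alpha>0$ and $\alpha\ne1$, then $\log R$ solves a hyperbolic affine recursion up to bounded errors. Summing the errors geometrically gives an exact solution $k$ of $k=\kappa^+(k^+)^\alpha$ with $R\asymp k$, and $k\in\mathbb H$ because this recursion is monotone. Both cases contradict (5.2). So $\alpha=1$, and (S) holds with $k_{\pm,n}=C_1^{\pm n}\prod_{l\le n}\kappa_l^{-1}$ for large $C_1$.

*Otherwise*, every large enough $\rho\in\mathcal D$ has infinitely many finite excursions. For a class $m$, let $m^*\in\mathbb H$ be its minimum over $[\rho,\rho_+]$. By (5.3), the first class of an excursion satisfies $m^*\lesssim\rho^-$ at entry, and the last class satisfies $\rho^-\lesssim m^*$ at exit. Ratios in $\mathbb H$ have limits. Hence, on late excursions, the class is constant and $m^*\asymp\rho^-$, with constants independent of $\rho$.

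Replace $\rho$ by $A\rho$ with $A$ real and large. Then $m^*\asymp\rho^-$ can hold with these constants only if $\alpha=1$, and it becomes $\kappa\rho\asymp\rho^-$. By (5.3), $R\asymp\rho$ at both ends. One class serves for a cofinal set of $\rho$. Let $k_-$ be one such $\rho$ and put $k_+=C_1^nk_-$. For large $C_1$, $k_+$ dominates this cofinal set, so $k_+\in\mathcal U$. This proves (E).

We rescale so that $\hat k_\pm\asymp1$. From now on, $J$ is a tail of $\mathbb N$ in case (S), and an excursion in case (E).

**Step 2: ascent on spheres.** Put $r_n=\chi_n(w_n)^{1/2}\asymp R_n$, $u_n=p_n/R_n$ and $\mu_n=R_{n+1}/R_n\asymp1$. For a unit vector $u$, let $s\,v(u)$ be the point of $[\chi_n=s^2]$ with outer normal $u$. Define
$$\varphi(u)=\Psi_n(s\,v(u))/s^2.$$
Strong convexity and smoothness show that $v$ is bi-Lipschitz, and that $\langle u,v(u)-v(u')\rangle$ is nonnegative and comparable to $\|u-u'\|^2$. The subgradient inequality for $\Psi_n$ then gives (H1). Since $p_n$ is normal to the level set, $(p_{n+1}-\mu_np_n)/r_n$ is a subgradient as required in (H2).

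To each critical value, attach the *growth factor*
$$\Lambda_i=c_i+\tfrac12s\partial_sc_i .$$
Consider any $K$-point $(w,p^+)$ of the graph of $\partial\Psi_n$ with $\chi_n(w)=s^2$ and $p^+\neq0$. Define $p,\mu,\Delta,t$ from it as above. Differentiating in $s$ gives
$$\langle p,s\partial_sw\rangle=2s^2,\qquad \langle p^+,s\partial_sw\rangle=s\partial_s(s^2t).$$
Since $s\partial_sw\lesssim s$, we get $t+\frac12s\partial_st=\mu+O(\mu\Delta)$. Lemma 4.1 ii) and the supremum principle yield, for all $i,j$,
$$\mu_n-\Lambda_i\lesssim|t_n-c_i|+\Delta_n,\qquad\Lambda_i-\Lambda_j\lesssim c_i-c_j.\tag{5.5}$$

**Step 3: normalization.** The next lemma is proved in Appendix A.3.

**Lemma 5.4.** For every $\Lambda\in K$, either $\Lambda\ge\hat k$ for some $k\in\mathcal U$, or $\Lambda\le\hat k$ for some $k\in\mathcal D$.

Moving $k_\pm$ toward the gap, we may thus assume that each index $i$ is either *ascending* ($\Lambda_i\ge\hat k_+$) or *descending* ($\Lambda_i\le\hat k_-$). After a further rescaling, we can arrange that
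$$\hat k_-\le1\le\hat k_+,\qquad\sqrt{k_-}\in\mathcal D,\qquad\sqrt{k_+}\in\mathcal U,$$
and that one of the following holds:

- **(a)** $k_-k_+=1$;
- **(b)** for no positive $\rho\not\asymp1$ in $\mathbb H$ does $s$ lie between $\rho^{1/2}$ and $\rho^{3/2}$.

To see this, put $M=k_+/k_-$ and $\alpha=\sup\{\alpha'\in[0,1]\mid k_-M^{\alpha'}\in\mathcal D\}$, and rescale by $k_-M^\alpha$. If $0<\alpha<1$, replace $k_\pm$ by $M^{\pm\varepsilon}$ to get (a). If $\alpha\in\{0,1\}$, one of $k_\pm$ equals $1$ and the displayed conditions hold. If (b) then fails for some $\rho$, replace the other one by $\rho^2$ and start again; the new $\alpha$ lies in $[\frac14,\frac34]$.

Put $\Gamma=\hat k_+-\hat k_-$, which is non-negligible because $k_+\gg k_-$. Let $\Gamma_0=\Gamma$ in case (a), and $\Gamma_0=0$ otherwise. Define
$$\omega_i=\Gamma_0+|\Lambda_i-1|.$$

**Step 4: verification of (H3).** The shift preserves the gap, because $\hat k\asymp1$ between $k_-$ and $k_+$. So, for positive $\mu\asymp1$ in $K$, the map $\tau:c(n,s)\mapsto c(n+1,\mu s)$ is an automorphism of $K$. We claim that, for bounded $c$,
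$$|\tau c-c|\le\beta+o(\Gamma_0+|\mu-1|).\tag{5.6}$$

This is clear for $c\in\mathbb H$. By Lemma 4.1 ii), it remains to treat an infinitesimal monomial $m=(s/\rho)^\alpha$ with $\alpha\ne0$. If $\hat\rho\not\asymp1$, both $m$ and $\tau m$ are below $2^{-n}$. Otherwise
$$\tau m-m\lesssim m\big(|\mu-1|+|\hat\rho-1|\big),$$
and there are three possibilities.

- If $\rho\asymp1$, then $\hat\rho-1$ is summable.
- If (a) holds and $\rho$ lies between two powers of $k_+$, then $\hat\rho-1\lesssim\Gamma_0$.
- In all other cases $m\le\min\{\rho,1/\rho\}^{|\alpha|/2}$, so $m|\hat\rho-1|$ is bounded by a multiple of the increments of a bounded element of $\mathbb H$.

This proves (5.6). Apply it to the points of a bounded definable set $S$, and use the supremum principle in both the point and $\mu$. We find that $S_{n+1}$ lies within $\beta_n+\varepsilon'(\Gamma_0+|r_{n+1}/r_n-1|)$ of $S_n$.

Use this for the graph of the Lipschitz function $u\mapsto s/\|\nabla\chi_n(sv(u))\|$, whose value at $u_n$ is $r_n/R_n$. It gives
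$$r_{n+1}/r_n-1\lesssim|\mu_n-1|+\Delta_n+\Gamma_0+\beta_n.$$
Together with (5.5), this proves (H3).

**Step 5: descent precedes ascent.** Call $i$ *remote* if $\omega_i+\Gamma\lesssim|t_n-c_i|+\Delta_n$ on all far enough $J$. We show that if $i$ is ascending, $j$ is descending and $c_i<c_j$, then $i$ or $j$ is remote.

Choose a small $\rho\in\mathcal U$ with $\hat k_-\le\hat\rho\le\hat k_+$. One can take $\rho\ll k_+$, or a small real multiple of $k_+$ if $\mathcal U$ contains no such element. Put $C_l(s)=s^2(c_l(s)-\hat\rho)$, so that $C_l'(s)=2s(\Lambda_l(s)-\hat\rho)$. On a region reaching up to $\rho$, the function $C_i$ is nondecreasing, $C_j$ is nonincreasing, and $C_i<C_j$. Integration gives
$$C_j(\rho/2)-C_i(\rho/2)\ge\tfrac34\Gamma\rho^2 .$$

The system rescaled by $\rho$ is bounded, and its energy in Proposition 5.3 is $r_n^2(t_n-\hat\rho)/(\rho\rho^+)$. Hence $r_n^2(t_n-\hat\rho)$ eventually stays on one side of a level in the middle third of $[C_i(\rho/2),C_j(\rho/2)]$. If it stays above, then
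$$r_n^2(t_n-c_i)\ge\tfrac14\Gamma\rho^2+C_i(2r_n)-C_i(r_n)\gtrsim r_n^2(\Gamma+\Lambda_i-\hat\rho),$$
because $\Lambda_i-\hat\rho$ is zero or comparable to a monomial. Thus $i$ is remote. If it stays below, the same computation shows that $j$ is remote.

**Step 6: conclusion.** Apply Lemma 5.2 ii) with $\varepsilon$ small.

If $i$ is remote, (5.1) and (5.5) bound $\sum_{J_i}(\Gamma+|\mu_n-1|)$. So $R$ and $k_\pm$ change by bounded factors on $J_i$.

If $i$ is not remote, (5.5) forces $\Lambda_i>0$ and $\Lambda_i\asymp1$. Then $\omega_i\lesssim|\log\Lambda_i|$, and for every interval $I\subset J_i$,
$$\sum_I|\log\mu_n-\log\Lambda_i|\le C+\tfrac12\sum_I|\log\Lambda_i| .$$
Up to a constant factor, $R/\sqrt{k_+}$ therefore cannot decrease on an ascending piece, and $R/\sqrt{k_-}$ cannot increase on a descending piece.

In case (S), the last piece is infinite, so it is not remote. We get $R\gtrsim\sqrt{k_+}$ or $R\lesssim\sqrt{k_-}$. The first contradicts (5.2), and the second contradicts $\sqrt{k_-}\in\mathcal D$.

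In case (E), take $\rho\ge\sqrt{k_-}$ so large in $\mathcal D$ that late excursions are far enough. By Step 5, among the pieces that are not remote, the descending ones come first. So the maximum of $R/\rho$ on an excursion is bounded by a constant times its larger endpoint value. Hence $R\lesssim\rho$, which contradicts $\rho\in\mathcal D$. ∎

## 6 The approximation terminates

We now prove Theorem 4.4. Suppose that $x\notin\mathbb H^N$.

For $a\in\mathbb H^N$, put $b=\nabla\chi^*(a)$. Then $x-a$ and $y-b$ form a system, with $\chi_n(w)=D_\chi(b_n+w,b_n)$ and $\Psi_n(w)=\psi(b_n+w)-\langle a_{n+1},w\rangle$. Let
$$\mathcal S=\{\rho\in\mathbb H_{>0}\mid x-a\lesssim\rho\text{ for some }a\in\mathbb H^N\}.$$
By Theorem 5.1, adding the leading term of $x-a$ to $a$ improves the approximation. So every $\rho\in\mathcal S$ admits $\rho'\in\mathcal S$ with $\rho'\ll\rho$. Call a sequence *thin* if it is $\ll\rho$ for all $\rho\in\mathcal S$. No difference $x-a$ is thin. We will construct one that is.

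### 6.1 A manifold of minimal dimension

Let $A\subset\mathbb H^N$ be definable and nonempty. If $\operatorname{dist}(a,A)\gg\|x-a\|$ for some $a$, then $\operatorname{dist}(x,A)$ is equivalent to an element of $\mathcal S$. Otherwise $\operatorname{dist}(x,A)$ is thin.

Choose a definable set at thin distance from $x$, of minimal dimension $m$. Then $m\ge1$. A definable set of dimension $m$ is covered by finitely many Lipschitz graphs over $m$ coordinates [22]. Extending the relevant graph, we may assume that our set is $P(\mathbb H^m)$, where $P$ is a definable Lipschitz graph parametrization. Let $q^0$ be the corresponding coordinates of $x$. Then $x-P(q^0)$ is thin.

Call a ball $\mathbb B(a,\rho)\subset\mathbb H^m$ *admissible* if $\rho\in\mathcal S$ and $q^0-a\ll\rho$. By minimality of $m$, every definable set with empty interior misses an admissible ball. Hence every definable set contains or misses an admissible ball.

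Let now $K=\mathbb H\langle q^0\rangle$. We view its elements as definable functions of a variable $q$ on small admissible balls. Applying Lemma 4.1 i) in each coordinate gives, for every $c\in K$,
$$\nabla c\lesssim c/\rho\quad\text{for some }\rho\in\mathcal S.\tag{6.1}$$
On a smaller admissible ball, $c$ is therefore equivalent to an element of $\mathbb H$. In particular, $c$ is negligible if and only if it is summable along one, hence every, sequence at thin distance from $q^0$.

We also record a consequence of Proposition 5.3.

**(F)** Let $x-a\ll\rho$, and let $F$ be a bounded $\mathbb H$-definable function on $\mathbb B(a,\rho)\subset\mathbb H^N$ with Lipschitz constant $\lesssim1/\rho$. Then $F_n(x_n)$ has finite length.

Indeed, $(x-a)/\rho$ has finite length, and the graph of the Lipschitz function $u\mapsto F(a+\rho u)$ moves by summable amounts.

Put $Q=\nabla\chi^*\circ P$ and $G=DQ^{\top}DP$. Both $P$ and $Q$ are $C^3$ on an admissible ball. The matrix $G$ is symmetric, since $DQ^\top P=\nabla(\chi\circ Q)$. It is uniformly positive definite by strong convexity. Define $q_n$ near $q^0_n$ by
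$$DP(q_n)^\top\big(y_n-Q(q_n)\big)=0.$$
By (6.1), the left side has derivative $-G+o(1)$ in $q$ on small balls. So $q_n$ is a definable Lipschitz function of $x_n$, and $q_n-q_n^0$ is thin. Put
$$z_n=x_n-P(q_n),\qquad \pi_n=DQ(q_n)^\top z_n .$$
Both are thin. By (F), the sequences $z/\rho$ and $\pi/\rho$ have finite length for every $\rho\in\mathcal S$. So does $c(q_n)$ for every bounded $c\in K$.

### 6.2 The reduced recursion

The following estimate, in the spirit of Verdier's condition [24], is proved in Appendix A.4.

**Lemma 6.1.** Let $E,T,\zeta,\nu$ be $K$-definable maps on a set $\Sigma$. Suppose that $dE=\langle T,dq\rangle+\langle\nu,d\zeta\rangle$ along definable families, in which $q$ may vary. For each $\Phi\in K$, there is $\rho\in\mathcal S$ such that, on $\Sigma$,
$$\|T-\nabla\Phi\|\le\big(|E-\Phi|+\|\zeta\|\|\nu\|\big)/\rho .$$

Apply it on $\{y\mid DP^\top(y-Q(q))=0\}$, with $E=D_\chi(y,Q(q))$, $\zeta=y-Q(q)$, $\nu=\nabla\chi(y)-P(q)$, $T=DQ^\top\nu$ and $\Phi=0$. We obtain
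$$\pi_n\lesssim\|z_n\|^2/\rho_0\quad\text{for some }\rho_0\in\mathcal S.\tag{6.2}$$

**Proposition 6.2.** There are $\Phi\in K$ and $Z\in K^m$ such that
$$DQ(q)^\top P^+(Z(q))=\nabla\Phi(q),\tag{6.3}$$
and such that, whenever $\rho\in\mathcal S$, $a\in\mathbb H^m$ and $q-a\lesssim\rho$,
$$\frac{Z(q)-a^+}{\rho^+}-\frac{q-a}{\rho}\quad\text{is negligible.}\tag{6.4}$$

*Proof.* Fix $\mu\in K$, to be chosen below. Let $\Sigma$ consist of the triples $(y,x^+,q^+)$ with $x^+\in\partial\psi(y)$, with $q^+$ in the shift of a fixed small admissible ball, and with $DP^+(q^+)^\top(y-Q(q))=0$. Put
$$\zeta=y-Q(q),\qquad \nu=x^+-P^+(q^+)-\mu\big(\nabla\chi(y)-P(q)\big),$$
$$E=\psi(y)-\mu D_\chi(y,Q(q))-\langle P^+(q^+),\zeta\rangle .$$
Differentiation gives $dE=\langle T,dq\rangle+\langle\nu,d\zeta\rangle$, where
$$T=DQ^\top\big(P^+(q^+)+\nu\big)+\mu\,DP^\top\zeta-D_\chi(y,Q(q))\nabla\mu .$$
By Lemma 4.2 i) at fixed $q$, followed by Lemma 6.1, there are finitely many $\Phi_i\in K$ such that
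$$\min_i\|T-\nabla\Phi_i\|\le A_\mu\|\zeta\|\|\nu\|,\tag{6.5}$$
where $A_\mu\le1/\rho_0$ after decreasing $\rho_0\in\mathcal S$.

Define $\tilde q_n$ near $q_n$ by $DP_{n+1}(q_{n+1})^\top(y_n-Q_n(\tilde q_n))=0$. The sequences $DP(q_n)$ and $DQ(q_n)$ have finite length. So $\tilde q_n-q_n\lesssim\delta_n\|z_n\|$, where $(\delta_n)$ is a summable sequence bounding their increments. Evaluating (6.5) at $q=\tilde q_n$ and $(y_n,x_{n+1},q_{n+1})$ gives
$$e_n:=\min_i\|DQ(\tilde q_n)^\top P^+(q_{n+1})-\nabla\Phi_i(\tilde q_n)\|$$
$$\lesssim\|\pi^+-\mu\pi\|+\frac{\|z\|}{\rho_0}\|z^+-\mu z\|+\delta\big(\|z^+\|+|\mu|\|z\|\big)+\|z\|^2\|\nabla\mu\| .$$
Use (6.2) and the finite length of $z/\rho$ and $\pi/\rho$. For $\rho\in\mathcal S$, we find that $e/\rho^+$ is bounded by a summable sequence plus a multiple of
$$\Big|\frac{\mu}{\hat\rho}-1\Big|\,\frac{\|z\|}{\rho}\Big(\frac{\|z\|}{\rho_0}+\delta\Big)+\frac{\|z\|^2\|\nabla\mu\|}{\rho^+}.\tag{6.6}$$

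We choose $\mu$ so that (6.6) is summable for all small $\rho\in\mathcal S$. Call $\mu\in K$ *adapted* if every $\rho\in\mathcal S$ admits $\rho'\ll\rho$ in $\mathcal S$ such that $(\rho'/\rho)(\mu/\hat\rho-1)$ is negligible. An adapted $\mu$ works: $z$ is thin, and (6.1) applied to $\mu-\hat\rho$ handles the last term.

Suppose that no $\mu_0\in K$ is adapted. For $\rho'\ll\rho$, the element $(\rho'/\rho)(\hat\rho'/\hat\rho-1)$ is the increment of $\rho'/\rho$, so it is negligible. If $\rho$ witnesses that $\mu_0$ is not adapted, it follows that
$$\hat\rho'-\mu_0\sim\hat\rho-\mu_0\quad\text{for all }\rho'\ll\rho\text{ in }\mathcal S.\tag{6.7}$$
Now treat $\mu$ as a parameter independent of $q$. The $\Phi_i$ and the least constant $A_\mu$ in (6.5) are $K$-definable functions of $\mu$. Since $\rho'\ll\rho$ implies $\hat\rho'<\hat\rho$, the values $\hat\rho$ for small $\rho\in\mathcal S$ lie in one interval on which $A_\mu$ has the form (4.1). By (6.7), the numbers $A_{\hat\rho}$ are all comparable for small $\rho$.

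We can therefore choose a small $\rho_0\in\mathcal S$ with $A_{\hat\rho_0}\le1/\rho_0$, and take $\mu=\hat\rho_0$. Then $\nabla\mu=0$, and (6.7) with $\mu_0=0$ gives $\hat\rho\sim\mu$ for $\rho\ll\rho_0$. So (6.6) is bounded by a multiple of $(\rho/\rho_0)|\hat\rho/\hat\rho_0-1|+\delta$, which is summable.

In both cases $e/\rho^+$ is summable for every $\rho\in\mathcal S$. The map $q^+\mapsto DQ(q)^\top P^+(q^+)$ has derivative $G+o(1)$ on the shifted ball. So each index $i$ that attains the minimum $e_n$ infinitely often has a solution $Z_i\in K^m$ of (6.3), and $\min_i\|q_{n+1}-Z_i(\tilde q_n)\|\lesssim e_n$.

Since $(q_n-a)/\rho$ has finite length, the smallest of the expressions (6.4) for the $Z_i$ is summable along $\tilde q_n$. As $K$ is ordered, one of them is negligible. One index works for arbitrarily small $\rho$. It then works for all $\rho$ and $a$, because bounded elements of $\mathbb H$ have summable increments. ∎

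By (6.4) and the finite length of $(q_n-a)/\rho$,
$$\sum_n\|q_{n+1}-Z_n(q_n)\|/\rho_{n+1}<+\infty\quad\text{for all }\rho\in\mathcal S.\tag{6.8}$$
Thus $Z$ maps $q$ into every shifted admissible ball, and $\sigma c=c^+\circ Z$ defines an extension of the shift to $K$. If $c$ is bounded, then $\sigma c-c$ is negligible, by (6.1), (6.8) and the finite length of $c(q_n)$.

The next lemma is proved in Appendix A.4.

**Lemma 6.3 (The recursion is almost affine).** The matrix $DZ$ is invertible, and $\rho\|D^2Z\|\|DZ^{-1}\|$ is negligible for some $\rho\in\mathcal S$.

### 6.3 End of the proof of Theorem 4.4

Differentiating (6.3) shows that $S=DQ^\top\sigma(DP)\,DZ$ is symmetric. Since $\sigma(DP)-DP$ is negligible,
$$DZ=(I+O(\beta))\,G^{-1}S .$$
Let $b\in\mathbb H^m$ be the center of a small admissible ball. By Lemma 6.3, $DZ=(I+O(\beta))DZ(b)$ on this ball. At $b$, write $G^{-1}S=V^{-1}DV$, where $D=\operatorname{diag}(d_i)$ is invertible and $V,V^{-1}$ are bounded matrices over $\mathbb H$. Then $V^+V^{-1}=I+O(\beta)$.

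We look for an exact solution $\bar q_{n+1}=Z_n(\bar q_n)$ by the classical dichotomy argument of Levinson type [3]. For $e_n=V_n(\bar q_n-q_n)$, the equation reads
$$e_{n+1}=D_ne_n+N_n(e_n)+F_n .\tag{6.9}$$
Here $N_n(0)=0$ and $\|N_n(e)-N_n(e')\|\le\beta_n\|D_n(e-e')\|$ within the ball. By (6.8), $F/\rho^+$ is summable for all $\rho\in\mathcal S$.

Each product $\prod_{l<n}|d_{i,l}|$ belongs to $\mathbb H$, and it either lies in $\mathcal S$ or is thin. For every small enough $\rho\in\mathcal S$, we eventually have $|d_i|\ge\hat\rho$ in the first case, and $|d_i|\le\hat\rho$ in the second.

Solve the diagonal equation $e^+=De+B$ by summing the coordinates of the first kind backward from infinity. Sum those of the second kind forward from zero at a large time $n_0$. The solution satisfies
$$\|e\|_\rho:=\sup_{n\ge n_0}\Big(\frac{\|e_n\|}{\rho_n}+\frac{\|D_ne_n\|}{\rho_{n+1}}\Big)\le C\sum_{n\ge n_0}\frac{\|B_n\|}{\rho_{n+1}} .$$
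For one small $\rho$ and large $n_0$, the contraction principle therefore gives a solution of (6.9) with $\|e\|_\rho\le1$.

For this solution, write $N_n(e_n)=B'_nD_ne_n$ with $\|B'_n\|\le\beta_n$. Let $\rho'\ll\rho$ belong to $\mathcal S$. Restart the resulting linear fixed point equation at a later time, using the values of $e$ as forward data. It is a contraction for both $\|\cdot\|_\rho$ and $\|\cdot\|_{\rho'}$. Uniqueness in the larger space gives $e\lesssim\rho'$. Hence $e$ is thin.

Consequently $\bar q$ eventually lies in every admissible ball, so it eventually stays inside or outside every $\mathbb H$-definable set. The extension property gives $\bar q\in\mathbb H^m$. Then $a=P(\bar q)$ belongs to $\mathbb H^N$ and $x-a$ is thin, a contradiction. ∎

## 7 Conclusion and perspectives

For subanalytic problems and $\lambda<1/L$, bounded FB sequences always end in a single stratum of any finite subanalytic stratification. A qualification condition is needed only to know which stratum this is. The possible behaviours of a run that does not terminate are listed below.

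| Limit ratio | Behaviour of $\Vert x_n-x_\infty\Vert$ |
|---|---|
| $\varrho=0$ | Q-superlinear |
| $0<\varrho<1$ | Q-linear with ratio $\varrho$ |
| $\varrho=1$ | $\sim An^{-1/(p-2)}$ with $p>2$ rational |

Our proof gives no bound on the identification time. It also leaves open the endpoint $\lambda=1/L$ for convex problems, which contains alternating projections. Finally, it relies on the preparation theorem, so it does not cover logarithmic singularities such as the entropy at the boundary of its domain.

## A Appendix

### A.1 Proof of Lemma 4.2

i) Put $m(t)=\inf\{\|z\|\|\xi\|\mid E=t\}$. For $\varepsilon\in K_{>0}$, choose a definable curve parametrized by $E=t$ on which $\|z\|\|\xi\|\le m(t)+\varepsilon$. By Lemma 4.1 i),
$$1=\langle\xi,z'\rangle\lesssim(m(t)+\varepsilon)/\operatorname{dist}(t,Z_\varepsilon).$$
The constant and the size of $Z_\varepsilon$ do not depend on $\varepsilon$. So $m$ vanishes on no interval, and has finitely many zeros. Repeating the computation with $\|z\|\|\xi\|\le2m(t)$ gives the claim.

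ii) By i), $\inf\{\|\xi\|\mid E=t\}$ is positive outside a finite set. Choose a curve that attains it within a factor $2$. On each of finitely many intervals, a real multiple of one coordinate of $z(t)$ serves as $\Theta$. Apply Lemma 4.1 i) to $\Theta$ and $\Theta'$, and add all exceptional points to the $c_i$.

iii) By transfer, we may work over $\mathbb R$. Extend $\Theta$ monotonically and minimize
$$\max\{\Theta\circ F,\Theta(t)\}+\alpha\sqrt{\|\cdot-z\|^2+\varepsilon^2},\qquad 0<\alpha<1.$$
A minimizer has $F\le F(z)$. If it had $F>t$, it would carry a subgradient with $\Theta'(F)\|\xi\|\le\alpha$, contradicting ii). So it lies in $[F\le t]$. Compare its value with the value at $z$, and let $\varepsilon\to0$ and $\alpha\to1$. ∎

### A.2 Proof of Lemma 5.2

We use (H3) for finitely many sets. By (H2) and Lemma 4.2,
$$\min_i|t_n-c_i|\lesssim\Delta_n.\tag{A.1}$$
Let $W$ be a bounded definable function on a subset of $X$, defined at $u_{n+1}$. Applying (H3) to its graph, and then (H1), gives a point $u$ with
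$$\|u-u_{n+1}\|\le\sigma_n,\quad W_n(u)\le W_{n+1}(u_{n+1})+\sigma_n,\quad\varphi_n(u)\ge t_n+c\Delta_n^2-C\sigma_n^2.\tag{A.2}$$
Put $\gamma_i=\eta(\omega_i+\gamma)$, where the real $\eta>0$ is small. The parameter $\varepsilon'$ is always small in terms of $\eta$.

**Proof of i).** We may assume that $|\ell-c_i|\ge\gamma_i$ for all $i$. By (H3) for $[\varphi\le\ell]$, it suffices to show that $\varphi_n(u)>\ell$ whenever $\|u-u_{n+1}\|\le\sigma_n$.

Call a step *long* if $\Delta_n\ge C_1\sigma_n$, for a large fixed $C_1$. For long steps, the claim follows from (H1). Otherwise let $c_j$ be nearest to $t_n$. By (A.1), $\sigma_n\lesssim\beta+\varepsilon'\omega_j$, which is an arbitrarily small fraction of $\gamma_j$. Therefore
$$|t_n-c_j|<\gamma_j/2\qquad\text{and}\qquad\varphi_n(u)>c_j-\gamma_j.$$
Since $\ell\le t_n$, we have $\ell\le c_j-\gamma_j$. This proves i).

**Proof of ii).** Let $\gamma$ be the minimum of $1/n$ and of all non-negligible elements among the $\omega_i$ and the $|c_i-c_j|$. The relation $c_i-c_j\ll\omega_i+\gamma$ is an equivalence. Keep one representative of each class. For small $\eta$, the intervals $[c_i-4\gamma_i,c_i+4\gamma_i]$ avoid the midpoints between consecutive representatives.

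By i), these midpoints and the levels $c_i\pm2\gamma_i$ are crossed only upward. The midpoints define the $J_i$. Each $J_i$ has at most three parts: below, inside and above the *window* $|t-c_i|\le2\gamma_i$. The steps between parts contribute at most $C+C\eta\omega_i$ each to (5.1).

*Outside the window.* By the proof of i), all steps are long. Also $|t_n-c_i|\lesssim\Delta_n$. Use (A.2) for $W=\Theta\circ\varphi$, restricted to this range of levels. By (H1), $u$ is at distance $\gtrsim\Delta_n$ from $[\varphi_n\le t_n]$. By Lemma 4.2 iii), $W_n(u_n)$ increases by at least a fixed multiple of $\Delta_n$. Since $W$ is bounded, $\sum\Delta_n\lesssim1$.

*Inside the window.* Use (A.2) for $W=(\varphi-c_i)/\gamma_i$. This gives
$$\sum\Delta_n^2/\gamma_i\lesssim1+\sum\big(\sigma_n+\sigma_n^2/\gamma_i\big).\tag{A.3}$$
If $\omega_i$ is not negligible, then $\gamma_i\le2\eta\omega_i$ and $\sigma_n\le\gamma_i+\varepsilon'\Delta_n$. Since $\Delta_n\le\gamma_i+\Delta_n^2/\gamma_i$, we obtain $\sum\Delta_n\lesssim1+\sum\gamma_i$. This gives (5.1) for small $\eta$.

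Suppose that $\omega_i$ is negligible. Then the class of $i$ has negligible diameter, so $|t_n-c_i|\lesssim\beta+\Delta_n$ and $\sigma_n\lesssim\beta+\varepsilon'\Delta_n$. By (A.3),
$$\sum n\Delta_n^2\le C'+C\varepsilon'\sum\Delta_n.\tag{A.4}$$
It remains to bound $\sum\Delta_n$.

Let $\Theta_\pm$ be the functions of Lemma 4.2 on the two intervals adjacent to the class. Extend them by constants, and take zero if the interval misses the range of $\varphi$. Choose a summable $b\in\mathbb H$ larger than $n^{-2}$, than $\omega_i$, than the diameter of the class, and than the elements $\beta$ given by (H3) for the graphs of $\Theta_\pm\circ\varphi$.

Let $\Theta_0(t)$ be the projection of $(t-c_i)/b$ onto $[-4,4]$. Choose a summable $b'\ge b$ larger than the element $\beta$ for the graph of $\Theta_0\circ\varphi$. Define the bounded nondecreasing function
$$\Xi(t)=\max\{\Theta_+(t),\Theta_+(c_i+2b)\}+\min\{\Theta_-(t),\Theta_-(c_i-2b)\}+\frac b{b'}\Theta_0(t).$$

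Near the window, the first two terms have Lipschitz constants $\lesssim1/b$, and the third has constant $1/b'$. Apply (A.2) separately to $\Theta_\pm\circ\varphi$ and $\Theta_0\circ\varphi$. The corresponding $\sigma_n$ are $\lesssim b+\varepsilon'\Delta_n$ and $\lesssim b'+\varepsilon'\Delta_n$. Apply (H3) also to the bounded elements $\Theta_\pm(c_i\pm2b)$ and $b/b'$. We obtain
$$\Xi_{n+1}(t_{n+1})\ge\Xi_n\big(t_n+\min\{c\Delta_n^2/2,\,b\}\big)-\beta_n-C\varepsilon'\Delta_n .\tag{A.5}$$

There are three kinds of steps.

- Steps with $\Delta_n<b'$ have bounded total length.
- Steps with $c\Delta_n^2/2>b$ satisfy $\Delta_n\lesssim n\Delta_n^2$, and are controlled by (A.4).
- For the remaining steps, $\Xi_n(t_n+c\Delta_n^2/2)-\Xi_n(t_n)\gtrsim\Delta_n$. If $|t_n-c_i|\le3b$, this comes from the third term of $\Xi$. Otherwise it comes from (H2) and Lemma 4.2 ii), which give $\Theta_\pm'\gtrsim1/\Delta_n$ on the interval concerned.

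Summing (A.5) yields $\sum\Delta_n\le C'+C\varepsilon'\sum\Delta_n$, where $C$ is independent of $\varepsilon'$. This proves (5.1) on finite intervals, and hence on all intervals. ∎

### A.3 Proof of Lemma 5.4

Suppose on the contrary that
$$\hat k<\Lambda<\hat k'\quad\text{for all }k\in\mathcal D,\ k'\in\mathcal U.\tag{A.6}$$
Then $\Lambda\asymp1$. Use Lemma 4.1 ii), and rescale by the partial products of the $\mathbb H$-part of $\Lambda$. We may then assume that $l=\log\Lambda$ is zero, or is infinitesimal with $l\asymp\kappa s^{-\alpha}$, where $\kappa\in\mathbb H_{>0}$ and $\alpha\ne0$.

The element $l$ is not negligible. Indeed, if $|l|\le\beta$, the two products $\prod(1\pm2\beta)$ lie on the same side of the gap, which contradicts (A.6). Thus $n^{-2}\le|l|\ll1$, and (A.6) gives $2^{-n}<s<2^n$. So $\kappa$ lies between two exponentials.

For $k\in\mathbb H_{>0}$ between two exponentials, and a monomial $M=ks^{\alpha'}$, put $M^\dagger=\log\hat k+\alpha'l$. By (A.6), $M\gg1$ implies $M^\dagger>0$.

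Choose $B\in\mathbb H_{>0}$, tending to $0$ or $+\infty$, with $|B^+-B|=\kappa$. Then $B^\dagger$ is not summable. With $M=B/s^\alpha\not\asymp1$, we have $l\asymp MB^\dagger$.

*If $M\ll1$*, then $l\ll B^\dagger$. So $s$ lies between $B^{-\varepsilon}$ and $B^\varepsilon$ for every real $\varepsilon>0$. Hence $B\to0$ and $l\lesssim B^{1/2}B^\dagger$, which is summable. This is a contradiction.

*If $M\gg1$*, then $M^\dagger\asymp l\asymp MB^\dagger$. Take an exponential $k_0\gg M$, and define $k_{j+1}=k_j^\dagger/|B^\dagger|$. If $k_j\gg M$, then $k_j^\dagger>M^\dagger$, so $k_{j+1}\gtrsim M$. Since $k_{j+1}\in\mathbb H$, in fact $k_{j+1}\gg M$.

Moreover $k_j^\dagger/(\log k_j)^2$ is summable, so $k_{j+1}\ll(\log k_j)^2$. All the $k_j$ lie in one finitely generated tame field. This contradicts Lemma 4.1 iii). ∎

### A.4 Proofs of Section 6

*Proof of Lemma 6.1.* A $K$-point of $\Sigma$ is a family depending on $q$. Differentiating it gives
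$$\|T-\nabla\Phi\|\le\|\nabla(E-\Phi)\|+\|\nu\|\|D\zeta\|.\tag{A.7}$$
By (6.1), each point satisfies the claim with its own $\rho$. If some $A\in K$ can replace $1/\rho$ for all points, the least such $A$ is attained within a factor $2$, and we are done.

Otherwise, choose definably, for each large $A\in K$, a point violating the bound with constant $A$. Prepare $E-\Phi$ and the coordinates of $\zeta$ as functions of $A$. For large $A$, each has the form $a(q)A^\alpha$ times an analytic unit in bounded elements of $K$ and in terms $b(q)A^{-\alpha'}$ with $\alpha'>0$. So each of them is either zero, or has its logarithmic gradient in $q$ bounded by one element of $K$, independently of $A$. Then (A.7), applied at fixed $A$, contradicts the choice of the points. ∎

*Proof of Lemma 6.3.* If $\det DZ=0$, the image of an admissible ball has empty interior, so it misses a shifted admissible ball. This contradicts (6.8). Thus $DZ$ is invertible.

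A definable map with invertible derivative is injective on each of finitely many pieces. So $Z$ has a definable inverse on a shifted admissible ball. For $\rho\in\mathcal S$, apply (6.1) to $Z^{-1}-a$ and then to $Z-a'^+$, with suitable centers $a,a'$. We get $\rho',\rho''\in\mathcal S$ with
$$DZ^{-1}\lesssim\rho/\rho'^+,\qquad DZ\lesssim\rho'^+/\rho''.$$
Choose $\rho$ such that $D^2Z\lesssim DZ/\rho$. Then
$$c:=\|D^2Z\|\|DZ^{-1}\|\lesssim1/\rho''.$$

Suppose that $c\rho$ is non-negligible for every $\rho\in\mathcal S$. Then so is $\rho'/\rho$, for all $\rho'\in\mathcal S$ and all small $\rho\in\mathcal S$. Differentiating (6.4) and using (6.1), we find that each $\rho\in\mathcal S$ admits $\rho'\in\mathcal S$ such that
$$(\rho'/\rho)\,\|DZ/\hat\rho-I\|\quad\text{is negligible.}\tag{A.8}$$
In particular, $DZ/\hat\rho=I+o(1)$ for small $\rho$.

Let $\mathcal T$ be the set of positive infinitesimals $k\in K$ with $k\gtrsim c\rho$ for some $\rho\in\mathcal S$. For $k\in\mathcal T$, write $\hat k=\sigma k/k$. Replacing $k$ by an equivalent element changes $\hat k$ negligibly. Since $k$ tends to zero and is not summable, $\hat k\sim1$. Put
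$$\Lambda=(\sigma c/c)\,DZ=I+o(1).$$

Up to a negligible relative error, the factor $\sigma c/c$ lies in $\mathbb H$. By (6.1), its logarithmic gradient is $\lesssim\beta/\rho\ll c$. Hence $\nabla\Lambda\asymp c$. By (6.1) again, for each $\mu\in\mathbb H$ there is $\rho\in\mathcal S$ with $\|\Lambda-\mu I\|\gtrsim c\rho$. It follows that $\|\Lambda-I\|\in\mathcal T$, and that $\|\Lambda-\hat kI\|\in\mathcal T$ for all $k\in\mathcal T$.

On the other hand, (A.8) shows that $(k'/k)\|\Lambda-\hat kI\|$ is negligible for some $k'\in\mathcal T$. Since $k'$ is not negligible, $\|\Lambda-\hat kI\|\ll k$.

Define $k_0=\|\Lambda-I\|$ and $k_{j+1}=\|\Lambda-\hat k_jI\|$. Then $k_{j+1}\ll k_j$, and the triangle inequality gives $|\hat k_j-\hat k_{j+1}|\sim k_{j+1}$. So the ratios $M_j=k_j/k_{j+1}\gg1$ satisfy
$$\log M_{j,n}\sim\sum_{l<n}k_{j+1,l}.$$
These sums diverge, so $\log M_{j+1}\ll\log M_j$. But all the $M_j$ lie in the model generated by $q$ and by a finitely generated tame field defining $Z$. This contradicts Lemma 4.1 iii). ∎

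### A.5 Proof of Corollary 3.3

Put $r_n=\|x_n-x_\infty\|$, $d_n=\|x_{n+1}-x_n\|$ and $F_n=f(x_n)-f(x_\infty)$. These sequences belong to $\mathbb H$, so all the ratios below have limits, possibly infinite. The sequence $r$ eventually decreases strictly to zero. By the Stolz–Cesàro theorem, $(x_n-x_{n+1})/(r_n-r_{n+1})$ has the same limit as $(x_n-x_\infty)/r_n$. This proves the first assertion, and gives $d\sim r-r^+$.

Let $\varrho=1$. Then $d^+\sim d$. Since $x_{n+1}$ minimizes $\lambda f+D_\vartheta(\cdot,x_n)$, with $\vartheta$ as in Lemma 2.2,
$$d_n^2\lesssim F_n-F_{n+1}\lesssim d_{n-1}^2+d_n^2,$$
and $f$ has a subgradient of norm $\lesssim d_n$ at $x_n$. In particular $F^+\sim F$.

The Łojasiewicz inequality for lower semicontinuous subanalytic functions [4] gives $F^\theta\lesssim d$ for some $\theta<1$. Summing $d\asymp(F-F^+)/d$ yields $r\lesssim F^{1-\theta}$. If $rd/F\to+\infty$, then $\log F/\log r\to+\infty$, which contradicts this bound. Thus $d\lesssim F/r$.

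Suppose that $F\not\asymp r^p$ for every rational $p$. Then Lemma 4.1 ii) applies over $\mathbb R\langle r\rangle$, with $s=F$. By transfer, the model $\mathbb R\langle r,F\rangle$ contains $\bar x$ and $v\in\partial f(\bar x)$ such that
$$\|\bar x-x_\infty\|=r,\qquad f(\bar x)-f(x_\infty)=s,\qquad v\lesssim s/r.$$
Differentiating in $s$ gives $s=\langle v,s\partial_s\bar x\rangle\ll r\|v\|$, a contradiction.

So $F/r^p$ has a positive finite limit for some rational $p$. By Stolz–Cesàro, $d/r^{p-1}$ has one too. Since $d\ll r$, we have $p>2$. The increments of $r^{2-p}$ then tend to a positive constant, which gives both equivalents. ∎
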